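\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjec}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\conj}{conj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sys}{sys}

\title[Conjugate radius and scalar curvature in dimension three]{Gromov's conjugate radius conjecture\\ and a sharp sphere theorem for three-manifolds\\ with positive scalar curvature}
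\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Positive scalar curvature, conjugate radius, sphere theorems, two-systole, Ricci flow}

\begin{document}

\begin{abstract}
Gromov conjectured that among open manifolds with a given positive lower bound on the scalar curvature, the round cylinder has the largest conjugate radius. We prove this in dimension three. The proof rests on a sharp curvature-free inequality, valid in all dimensions: in a manifold with conjugate radius at least $a$, every essential two-sphere has area at least $4a^2/\pi$. As applications we obtain an optimal differentiable sphere theorem and rigidity results.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The basic link between scalar curvature and conjugate points is a classical inequality. (All manifolds are connected and without boundary.)

\begin{theorem}[Green \cite{Green}]\label{thm:green}
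A closed Riemannian $n$-manifold $M$ with conjugate radius $\conj M\geq a$ satisfies
\[
\int_M\scal_M\dvol_M\leq n(n-1)\frac{\pi^2}{a^2}\vol M .
\]
\end{theorem}

In particular, $\scal_M\geq n(n-1)$ forces $\conj M\leq\pi$ when $M$ is closed. Green's proof averages the index forms of the fields $\sin(\pi t/a)V(t)$, with $V$ parallel, under the geodesic flow. On an open manifold this average need not exist. Nevertheless, Shen \cite{Shen} conjectured that there one even has $\conj M<\pi$, and Gromov predicted the optimal constant, which is that of the round cylinder $S^{n-1}\times\R$.

\begin{conjec}[{Gromov \cite{Gromov25}; see \cite[Conjecture 1.1]{CLi}}]\label{conj:gromov}
A complete noncompact Riemannian $n$-manifold $M$ with $n\geq3$ and $\scal_M\geq n(n-1)$ satisfies
\[
\conj M\leq\pi\sqrt{\frac{n-2}{n}} .
\]
\end{conjec}

The weaker bound $\conj M\leq\pi$ is known under various additional hypotheses on the Ricci curvature, the volume or the spectrum (see \cite{Shen}, \cite{BZhu}, \cite{Kwong}, \cite{GeZhang}). C.~Li \cite{CLi} proved the conjecture when $\Ric_M\geq0$, and R.~Li \cite{RLi} proved its four-dimensional analogue for bi-Ricci curvature. In dimension three, assuming only $\scal_M\geq6$, Richard \cite{Richard} showed that $\inj M\leq2\pi/3$. Ge and C.~Li \cite{GeLi} recently strengthened this to $\conj M\leq2\pi/3$ and left the optimal constant open.

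Our main result settles Conjecture~\ref{conj:gromov} in dimension three:

\begin{theorem}\label{thm:main}
Every complete noncompact Riemannian three-manifold $M$ with $\scal_M\geq6$ satisfies $\conj M\leq\pi/\sqrt3$.
\end{theorem}

A quantitative version, in the form of a diameter bound, is Theorem~\ref{thm:diam} below. One consequence is a differentiable sphere theorem whose constant cannot be lowered, as $S^2(1/\sqrt3)\times S^1$ shows:

\begin{cor}\label{cor:sphere}
Every complete Riemannian three-manifold $M$ with
\begin{align*}
\scal_M&\geq6 & \conj M&>\pi/\sqrt3
\end{align*}
is diffeomorphic to a spherical space form.
\end{cor}

By the Gauss--Bonnet formula, Theorem~\ref{thm:green} says for $M=S^2$ that $\area M\geq4a^2/\pi$. We derive Theorem~\ref{thm:main} by extending this inequality to two-spheres in an arbitrary manifold:

\begin{theorem}\label{thm:area}
Let $M$ be a complete Riemannian manifold of any dimension with $\conj M\geq a$. Then every smooth map $f\colon S^2\to M$ with
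\[
\area f<\frac{4a^2}{\pi}
\]
is null-homotopic in the open $a$-neighborhood of its image.
\end{theorem}

The constant is sharp for $S^2\times\R^k$ and for the lines in a complex projective space. Since it matches the known upper bounds for the area of essential spheres in positive scalar curvature, we also get rigidity:

\begin{cor}\label{cor:rigid}
Let $M$ be a closed Riemannian three-manifold with $\scal_M\geq6$ and $\conj M\geq\pi/\sqrt3$. Then $M$ is diffeomorphic to a spherical space form, or its universal covering is isometric to $S^2(1/\sqrt3)\times\R$.
\end{cor}

For the products $S^2\times T^{n-2}$, whose injectivity radius was studied in \cite{Richard}, the optimal bound is as follows:

\begin{cor}\label{cor:torus}
Let $M$ be a closed oriented Riemannian $n$-manifold, $3\leq n\leq7$, which admits a map of nonzero degree to $S^2\times T^{n-2}$. If $\scal_M\geq2$, then $\conj M\leq\pi$. Equality holds exactly when the universal covering of $M$ is isometric to $S^2(1)\times\R^{n-2}$.
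\end{cor}

Our starting point is the method by which Tuschmann and Wiemeler \cite{TW} proved the stability of Green's theorem: assume a sequence of counterexamples, pass to a limit, and test the limiting geodesics with Green's fields. Here we face two difficulties. The metric which $f$ induces on $S^2$ inherits no bound on its conjugate radius. Moreover, as is remarked in \cite{TW}, the conjugate radius is hard to control under the Ricci flow. We therefore replace it by an invariant $\mu$ of Riemannian two-spheres, which records only that short loops can be filled consistently. The limit argument shows that $\mu^2$ decreases under the Ricci flow at most as fast as it does on a round sphere. As the extinction time is determined by the area, Theorem~\ref{thm:area} follows.

Several other ideas are borrowed. The lifting of short loops is that of Klingenberg's long homotopy lemma \cite{Kl}. Fillings of $\theta$-graphs go back to Gromov \cite{Gromov83} and were used on two-spheres by Nabutovsky and Rotman \cite{NR} and Sabourau \cite{Sab}. Our consistency axiom is modeled on the slopes of Robertson and Seymour \cite{RS}. Following a min-max quantity up to the extinction time is the strategy of Perelman \cite{Per} and Colding and Minicozzi \cite{CM}, which Marques and Neves \cite{MN} used to prove sharp inequalities. Finally, the passage from three-manifolds to two-spheres uses Gromov's $\mu$-bubbles \cite{Four} (the two uses of the letter $\mu$ are unrelated), as in \cite{Richard} and \cite{GeLi}. Ge and Li estimate the intrinsic radius of these spheres, while we use their area.

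\begin{remark}
One cannot prove Theorem~\ref{thm:area} by sweeping out $S^2$ with loops shorter than $2a$. This would give every sphere of area $A$ a closed geodesic of length at most $\sqrt{\pi A}$, which fails for smoothings of the doubled equilateral triangle (see \cite{CK}). This is the reason why $\theta$-graphs appear.
\end{remark}

\begin{remark}
We do not prove Conjecture~\ref{conj:gromov} for $n\geq4$. The obstacle is described at the end of the paper.
\end{remark}

Section~\ref{sec:prelim} collects the tools and introduces the invariant $\mu$. Theorems~\ref{thm:area} and~\ref{thm:main} are proved in Section~\ref{sec:proof}, and the three corollaries in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\noindent Throughout, $\Sigma$ is the two-sphere, $g$ is a smooth metric on it, and $K$, $d$ and $L$ are the Gauss curvature, distance and length. Paths and loops are continuous, and $d(\gamma,\gamma')$ is their uniform distance. Homotopies of loops are free. We call a loop a closed geodesic if its parametrization by arc length is one.

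We shall need Green's averaging along a single closed orbit.

\begin{lemma}\label{lem:green}
Let $\gamma$ be a loop of length $2\pi$ in $(\Sigma,g)$. Assume that $\gamma$ is not a closed geodesic, or that $\int_\gamma K\,ds>2\pi$. Then for every $\epsilon>0$ there are a parameter interval $J$ with $L(\gamma|_J)\leq\pi$ and a loop $\gamma'$, equal to $\gamma$ outside $J$, with $L(\gamma')<2\pi$ and $d(\gamma,\gamma')<\epsilon$.
\end{lemma}

\begin{proof}
If $\gamma$ is not a closed geodesic, it has arbitrarily short arcs which are not minimizing, and we replace one of them by a segment. Otherwise, parametrizing by arc length, we have
\[
\int_0^{2\pi}\!\!\int_0^\pi\big(\cos^2t-K(\gamma(s+t))\sin^2t\big)\,dt\,ds=\frac\pi2\Big(2\pi-\int_\gamma K\,ds\Big)<0 .
\]
So on some arc $\gamma|_{[s,s+\pi]}$ the normal field of length $\sin t$ has negative index form. The corresponding variation shortens this arc.
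\end{proof}

We also use the behavior of the Ricci flow on $\Sigma$.

\begin{theorem}[Hamilton \cite{Ham}, Chow \cite{Chow}]\label{thm:flow}
If $g$ has area $A$, then the solution of $\partial_tg_t=-2K_{g_t}g_t$, $g_0=g$, exists on $[0,T)$ with $T=A/8\pi$. As $t\to T$, the metrics $g_t/(2T-2t)$ converge smoothly to a metric of curvature one.
\end{theorem}

A loop in $\Sigma$ has many homotopy classes of fillings, while a loop in $S^3$ has only one. To keep track of fillings we therefore use the Hopf fibration $p\colon S^3\to\Sigma$. The \emph{length} of a path or loop $c$ in $S^3$ will always mean $L(c):=L(p\circ c)$. A loop is \emph{$r$-short} if its length is less than $2r$. A homotopy is $r$-short if the supremum of the lengths of its loops is less than $2r$.

A \emph{$\theta$-graph} is a triple $(e_1,e_2,e_3)$ of paths, called edges, with a common initial point and a common end point. Its loops are $e_1\bar e_2$, $e_1\bar e_3$ and $e_2\bar e_3$, where the bar denotes reversal. Nothing is required to be embedded.

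\begin{definition}
An \emph{$r$-system} for $g$ is a set $\F$ of $r$-short loops in $S^3$ with the following properties.
\begin{itemize}
\item[(S1)] $\F$ contains the constant loops.
\item[(S2)] If one end of an $r$-short homotopy lies in $\F$, so does the other.
\item[(S3)] If all edges of a $\theta$-graph $(e_1,e_2,e_3)$ have length less than $r$, and if $e_1\bar e_2\in\F$ and $e_1\bar e_3\in\F$, then $e_2\bar e_3\in\F$.
\end{itemize}
It is \emph{proper} if it contains no loop which lies in a fiber of $p$ and has degree $\pm1$ there. We let $\mu(g)$ be the supremum of all $r>0$ for which $g$ has a proper $r$-system, with $\sup\emptyset=0$.
\end{definition}

Monotone reparametrizations are realized by homotopies of constant length, so they do not affect membership in $\F$.

\begin{lemma}\label{lem:theta}
Let $\F$ be an $r$-system, and let $(e_1,e_2,e_3)$ be a $\theta$-graph whose three loops are $r$-short. If $e_1\bar e_2\in\F$, then $e_1\bar e_3\in\F$ if and only if $e_2\bar e_3\in\F$.
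\end{lemma}

\begin{proof}
Let $\ell\geq\ell'\geq\ell''$ be the lengths of the edges. Move the initial point along the longest edge through the length $(\ell-\ell')/2$, adding the traversed arc to the other two edges. Two of the loops keep their lengths, and the length of the third stays at most $\ell+\ell''<2r$. At the end all edges have length at most $(\ell+\ell')/2<r$. By (S2) we may thus assume that all edges are shorter than $r$.

By (S1) and (S2) we have $e_1\bar e_1\in\F$. So (S3) for $(e_1,e_2,e_1)$ gives $e_2\bar e_1\in\F$. Now apply (S3) to $(e_1,e_2,e_3)$ and to $(e_2,e_1,e_3)$.
\end{proof}

\begin{lemma}\label{lem:mu}
\begin{itemize}
\item[(a)] If $g'\geq\lambda^2g$ for a constant $\lambda>0$, then $\mu(g')\geq\lambda\mu(g)$.
\item[(b)] A metric of curvature one has $\mu\leq\pi$.
\item[(c)] If $\mu(g)>0$, then $g$ has a proper $\mu(g)$-system.
\end{itemize}
In particular, by {\rm(a)} and {\rm(b)}, $\mu$ is finite and continuous in the $C^0$ topology.
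\end{lemma}

\begin{proof}
(a) The loops of a proper $r$-system for $g$ which are $\lambda r$-short for $g'$ form a proper $\lambda r$-system for $g'$.

(b) Lift the homotopy through the parallels from pole to pole, starting with a constant loop in $S^3$. Since $p$ has Euler number $\pm1$, the lift ends in a loop of degree $\pm1$ in a fiber. It is $r$-short for every $r>\pi$.

(c) Let $\F_r$ be the intersection of all $r$-systems, which is itself an $r$-system. For $r<r'$ the $r$-short loops of an $r'$-system form an $r$-system. Hence $\F_r\subset\F_{r'}$, and $\F_r$ is proper for $r<\mu(g)$. Each instance of (S2) or (S3) for $\mu(g)$ is an instance for all $r$ slightly below $\mu(g)$. So $\bigcup_{r<\mu(g)}\F_r$ is a proper $\mu(g)$-system.
\end{proof}

The conjugate radius enters only through the next lemma.

\begin{lemma}\label{lem:lift}
Let $M$ be complete with $\conj M\geq a$, and let $f\colon(\Sigma,g)\to M$ be smooth and $1$-Lipschitz. If $f$ is not null-homotopic in the open $a$-neighborhood $W$ of its image, then $\mu(g)\geq a$.
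\end{lemma}

\begin{proof}
For $x\in\Sigma$ let $B_x$ be the open ball of radius $a$ in $T_{f(x)}M$. An \emph{exponential lift} of a loop $\gamma$ in $\Sigma$ is a loop $\xi$ in $B_{\gamma(0)}$ with $\xi(0)=0$ and $\exp\circ\,\xi=f\circ\gamma$. The map $(x,v)\mapsto(x,\exp v)$, $v\in B_x$, is a local diffeomorphism to $\Sigma\times M$. So $\xi$ is unique if it exists, and the Gauss lemma gives $|\xi|\leq L(\gamma)/2$.

For $b<a$ this map has local inverses of uniform size along the compact set $\{|v|\leq b\}$. Hence there is $\delta(b)>0$ such that, if a loop $\gamma$ of length at most $2b$ has an exponential lift, then every loop $\gamma'$ with $d(\gamma,\gamma')<\delta(b)$ has one, depending continuously on $\gamma'$. Along an $a$-short homotopy, therefore, either no loop has an exponential lift, or all do and the lifts vary continuously.

Let $\F$ consist of the $a$-short loops $c$ in $S^3$ with the following two properties. First, $p\circ c$ has an exponential lift $\xi$. Second, if $\hat\xi$ is a disc filling $\xi$ in its ball and $\hat c$ is a disc filling $c$ in $S^3$, then $\exp\circ\,\hat\xi$ and $f\circ p\circ\hat c$ are homotopic in $W$ relative to the boundary. The choice of the discs is irrelevant, because balls and $S^3$ are $2$-connected.

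Axiom (S1) is clear, and (S2) follows from the continuity of the lifts. In the situation of (S3), the two given exponential lifts agree along $e_1$, and so they define a lift of the whole $\theta$-graph. Gluing the discs for $e_1\bar e_2$ and $e_1\bar e_3$, and their homotopies, along $e_1$ shows that $e_2\bar e_3\in\F$.

If $c$ has degree $\pm1$ in a fiber, then $\xi=0$, and $p\circ\hat c$ is a sphere of degree $\pm1$ in $\Sigma$. So $c\notin\F$ by the assumption on $f$, and $\F$ is proper.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

The core of the argument is the following stability property of proper systems.

\begin{prop}\label{prop:key}
Assume that $g$ has a proper $r$-system, and let $\kappa>\pi^2/r^2$. Then for all sufficiently small $\tau>0$ the metric
\[
g^\tau=\big(1+\tau(\kappa-K)\big)^2g
\]
has a proper $r$-system as well.
\end{prop}

We first fix notation and prove two lemmas. By scaling we may assume that $r=\pi$ and $\kappa>1$. The $g^\tau$-length is
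\[
L_\tau=L+\tau\Phi,\qquad\text{where }\ \Phi(\gamma)=\int_\gamma(\kappa-K)\,ds .
\]
From now on \emph{short} means $\pi$-short for $g$. Fix a proper $\pi$-system $\F$ for $g$. For a short loop $c$ in $S^3$ put $\sigma(c)=1$ if $c\in\F$, and $\sigma(c)=0$ otherwise. We want to extend $\sigma$ to the loops with $L_\tau<2\pi$.

Call a loop $\gamma$ in $\Sigma$ \emph{regular} if $L(\gamma)\leq2\pi$ and $\gamma$ is not a closed geodesic of length $2\pi$ with $\Phi(\gamma)>0$. Lemma~\ref{lem:green} applies to all regular loops of length $2\pi$. In particular, every regular loop is a uniform limit of short loops.

Fix $\rho>0$ smaller than the convexity radius of $g$. Let $U(\gamma,\epsilon)$ be the set of all loops $\gamma'$ in $\Sigma$, of any length, with $d(\gamma,\gamma')<\epsilon$. It is contractible for $\epsilon\leq\rho$. A loop or homotopy in $S^3$ lies \emph{over} a set $U$ of loops if its projection lies in $U$. Since $p$ induces a fibration of free loop spaces, we have:
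\begin{itemize}
\item[($*$)] If $U\subset U(\gamma,\rho)$ is path-connected, then two loops over $U$ which are homotopic over $U(\gamma,\rho)$ are homotopic over $U$.
\end{itemize}
Call $U$ \emph{neutral} if $\sigma(c_0)=\sigma(c_1)$ for any two short loops $c_0,c_1$ which are homotopic over $U$. Here the homotopy need not be short. Subsets of neutral sets are neutral.

\begin{lemma}\label{lem:neutral}
If $\gamma$ is regular, then $U(\gamma,\epsilon)$ is neutral for some $\epsilon>0$.
\end{lemma}

\begin{proof}
Assume first that $L(\gamma)<2\pi$. Divide $\gamma$ into $N$ arcs of length less than $\rho/8$, and let $\gamma_*$ be the inscribed geodesic polygon. Choose $\epsilon<\rho/8$ with $L(\gamma)+2N\epsilon<2\pi$. Given a short loop in $U(\gamma,\epsilon)$, straighten its $N$ arcs by replacing growing initial pieces by segments. Then move the vertices along segments to those of $\gamma_*$. This is a short homotopy to $\gamma_*$ inside $U(\gamma,\rho)$.

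Now let $c_0,c_1$ be short and homotopic over $U(\gamma,\epsilon)$. Lifting the above homotopies, we deform them into loops over $\gamma_*$ without changing $\sigma$. By ($*$) these two loops are homotopic over $\{\gamma_*\}$, and such a homotopy is short. So $\sigma(c_0)=\sigma(c_1)$.

Assume next that $L(\gamma)=2\pi$. Take $J=[t_0,t_1]$ and $\gamma'$ from Lemma~\ref{lem:green} with $d(\gamma,\gamma')<\rho/4$. Put $\delta=2\pi-L(\gamma')$, and let $J^c$ be the complementary interval. By the first case, $U(\gamma',\epsilon')$ is neutral for some $\epsilon'<\rho/4$.

For a short loop $\beta\in U(\gamma,\epsilon)$ define $\beta'$ as follows. On $J^c$ it equals $\beta$. On $J$ it runs along a segment from $\beta(t_0)$ to $\gamma(t_0)$, then along $\gamma'|_J$, and then along a segment to $\beta(t_1)$. If $\epsilon$ is small and the segments are traversed quickly, then $\beta'\in U(\gamma',\epsilon')$. Length is lower semicontinuous on each of $J$ and $J^c$, and $L(\beta)<L(\gamma)$. So for small $\epsilon$ all such $\beta$ satisfy
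\begin{gather*}
L(\beta|_J)\leq L(\gamma|_J)+\delta/4,\qquad L(\beta|_{J^c})\leq L(\gamma|_{J^c})+\delta/4,\\
L(\beta'|_J)\leq L(\gamma|_J)-\delta/2 .
\end{gather*}
As $L(\gamma|_J)\leq\pi$, all three loops of the $\theta$-graph formed by these arcs are short.

Let $c$ be a loop over $\beta$. Lift the pointwise geodesic homotopy from $\beta$ to $\beta'$ to a homotopy $H$ which starts at $c$ and is stationary on $J^c$. It lies over $U(\gamma,\rho)$ and ends at a short loop $c'$. Put $e=c|_J$ and $e'=c'|_J$. The restrictions of $H$ to the boundaries of the rectangles $[t_0,t]\times[0,1]$, $t\in J$, join a constant loop to $e\bar e'$. Their lengths are at most $L(e)+L(e')<2\pi$, because
\[
d(\beta(t),\beta'(t))\leq L(\beta|_{[t,t_1]})+L(\beta'|_{[t,t_1]}).
\]
So $e\bar e'\in\F$, and Lemma~\ref{lem:theta} gives $\sigma(c)=\sigma(c')$.

Finally, if two short loops $c_0,c_1$ are homotopic over $U(\gamma,\epsilon)$, then $c_0',c_1'$ are homotopic over $U(\gamma,\rho)$. By ($*$) they are homotopic over the neutral set $U(\gamma',\epsilon')$. Hence $\sigma(c_0)=\sigma(c_0')=\sigma(c_1')=\sigma(c_1)$.
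\end{proof}

\begin{lemma}\label{lem:extend}
There is $\tau_0>0$ such that $\sigma$ extends to the set
\[
\D=\{c:\ L_\tau(c)<2\pi\text{ for some }\tau\in[0,\tau_0]\}
\]
of loops in $S^3$, with the following properties.
\begin{itemize}
\item[(a)] For every regular $\gamma$ there is $\epsilon_\gamma>0$ such that $\sigma$ agrees on any two loops of $\D$ which are homotopic over $U(\gamma,\epsilon_\gamma)$.
\item[(b)] $\sigma$ is constant along every homotopy inside $\D$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a loop \emph{$\tau$-new} if $L_\tau<2\pi\leq L$. Such a loop has $\Phi<0$, so the set of $\tau$-new loops shrinks as $\tau$ decreases. We claim that there are $\epsilon\in(0,\rho/4)$ and $\tau_0>0$ such that every $\tau_0$-new loop $\gamma$ in $\Sigma$ satisfies:
\begin{equation}\label{eq:new}
U(\gamma,4\epsilon)\text{ is neutral, and }U(\gamma,\epsilon)\text{ contains a short loop.}
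\end{equation}

Both conditions are invariant under orientation preserving homeomorphisms of the parameter circle. Let $\tau_k\to0$, and let $\gamma_k$ be $\tau_k$-new. Then $L(\gamma_k)\to2\pi$. After reparametrization the $\gamma_k$ are uniformly Lipschitz, and a subsequence converges uniformly to a loop $\gamma_\infty$ with $L(\gamma_\infty)\leq2\pi$. For a large constant $C$ the functional $CL+\Phi$ is a Riemannian length, hence lower semicontinuous. So if $L(\gamma_\infty)=2\pi$, then $\Phi(\gamma_\infty)\leq0$. In any case $\gamma_\infty$ is regular.

By Lemma~\ref{lem:neutral}, the sets $U(\gamma_k,1/k)$ are then neutral for infinitely many $k$. As the sequence was arbitrary, the first condition in \eqref{eq:new} holds for some $\epsilon$ and $\tau_0$. Fix this $\epsilon$. Since $\gamma_\infty$ is a limit of short loops, the same argument gives the second condition after decreasing $\tau_0$. This proves the claim.

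Every loop in $\D$ is short or $\tau_0$-new. If $c$ is $\tau_0$-new and lies over $\gamma$, set $\sigma(c)=\sigma(c')$, where $c'$ is any short loop homotopic to $c$ over $U(\gamma,4\epsilon)$. By \eqref{eq:new} such a loop exists and its choice is irrelevant. For such $c$ we have
\begin{equation}\label{eq:local}
\sigma(c_1)=\sigma(c)\quad\text{if $c_1\in\D$ is homotopic to $c$ over $U(\gamma,2\epsilon)$.}
\end{equation}
If $c_1$ is short, this is the definition. If $c_1$ is $\tau_0$-new, it is homotopic to a short loop over $U(p\circ c_1,\epsilon)\subset U(\gamma,4\epsilon)$, and this short loop computes both values.

For (a), choose $\epsilon_\gamma\leq\epsilon$ such that $U(\gamma,\epsilon_\gamma)$ is neutral. If both loops are short, use neutrality, and otherwise use \eqref{eq:local}. Along a homotopy in $\D$, the function $\sigma$ is locally constant at the short loops by (a), and at the others by \eqref{eq:local}. This gives (b).
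\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
For $0<\tau\leq\tau_0$ put
\[
\F^\tau=\{c:\ L_\tau(c)<2\pi,\ \sigma(c)=1\}.
\]
This set satisfies (S2) for $g^\tau$ by Lemma~\ref{lem:extend}(b). It contains the same loops of length zero as $\F$, so it satisfies (S1) and the condition for properness. It remains to verify (S3) for small $\tau$.

Call a $\theta$-graph in $S^3$ \emph{faulty} if its loops lie in $\D$ and
\[
\sigma(e_1\bar e_2)=\sigma(e_1\bar e_3)=1,\qquad\sigma(e_2\bar e_3)=0 .
\]
This property is preserved by homotopies during which the loops stay in $\D$. Since $\F$ satisfies (S3),
\begin{equation}\label{eq:nofault}
\text{no $\theta$-graph with all edges of $g$-length less than $\pi$ is faulty.}
\end{equation}
Suppose that there are $\tau_k\to0$ and faulty $\theta$-graphs $\Theta_k$ whose edges satisfy $L_{\tau_k}<\pi$. We shall contradict \eqref{eq:nofault}. All deformations will be described in $\Sigma$ and are to be lifted to $S^3$.

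\smallskip
\emph{Step 1: The limit graph.} Fix $N\geq2$ with $\pi/N$ less than half the convexity radius of $g^\tau$ for all small $\tau\geq0$. Divide each edge of $p\circ\Theta_k$ into $N$ arcs of equal $g^{\tau_k}$-length, reparametrize, and straighten these arcs. This does not increase $L_{\tau_k}$. So we may assume that the edges are $g^{\tau_k}$-geodesic polygons, with vertices at the parameters $j/N$ and sides shorter than $\pi/N$.

The vertices form a point $q_k$ of the compact manifold $P=\Sigma^{2+3(N-1)}$, and we may assume that $q_k\to q$. Then $p\circ\Theta_k$ converges uniformly to the $\theta$-graph $(\alpha_1,\alpha_2,\alpha_3)$ of $g$-geodesic polygons with vertices $q$. Let $x$ be its initial point and $y$ its end point.

For $q'$ near $q$, let $E_i(q',\tau)$ be the $g^\tau$-length of the $i$-th $g^\tau$-geodesic polygon with vertices $q'$. Then $E_i(q,0)\leq\pi$. Let $I$ be the set of indices for which equality holds. For $i\in I$ all sides of $\alpha_i$ have length $\pi/N$. So $E_i$ is smooth near $(q,0)$, and $\partial_\tau E_i(q,0)=\Phi(\alpha_i)$. Write $dE_i$ for the differential of $E_i(\cdot,0)$ at $q$.

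Suppose that some $X\in T_qP$ satisfies $dE_i(X)<\Phi(\alpha_i)$ for all $i\in I$. Work in a chart around $q$. For large $k$ and $i\in I$, the function
\[
s\mapsto E_i(q_k+sX,\tau_k-s),\qquad0\leq s\leq\tau_k,
\]
is decreasing, so it stays below $\pi$. For $i\notin I$ it stays below $\pi$ by continuity. The corresponding polygons deform $\Theta_k$, with all loops in $\D$, into a $\theta$-graph with edges of $g$-length less than $\pi$. This contradicts \eqref{eq:nofault}.

So there is no such $X$, and in particular $I\neq\emptyset$. By the separation theorem for convex sets there are $\lambda_1,\lambda_2,\lambda_3\geq0$ with sum one, and with $\lambda_i=0$ for $i\notin I$, such that
\[
\sum\lambda_i\,dE_i=0,\qquad\sum\lambda_i\Phi(\alpha_i)\leq0 .
\]
Varying the inner vertices shows that each $\alpha_i$ with $\lambda_i>0$ is an unbroken geodesic of length $\pi$. We parametrize geodesic edges of length $\pi$ by arc length, and write $v_i=\alpha_i'(0)$ and $w_i=\alpha_i'(\pi)$. Varying $x$ and $y$ now gives
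\begin{equation}\label{eq:balance}
\sum\lambda_iv_i=0,\qquad\sum\lambda_iw_i=0,\qquad\sum\lambda_i\int_{\alpha_i}K\,ds\geq\kappa\pi>\pi .
\end{equation}

\smallskip
\emph{Step 2: Second variation.} We prove the following two statements.
\begin{itemize}
\item[(A)] The three loops of $(\alpha_1,\alpha_2,\alpha_3)$ are regular.
\item[(B)] $(\alpha_1,\alpha_2,\alpha_3)$ is a uniform limit of $\theta$-graphs whose edges have $g$-length less than $\pi$.
\end{itemize}

Let $\lambda_i>0$, and let $\nu_i$ be a parallel unit normal along $\alpha_i$. Consider a field $Y_i=b_i\alpha_i'+\psi_i\nu_i$ with $b_i$ constant. For $z\in T_x\Sigma$ let $Z_i$ be a smooth field along $\alpha_i$ with $Z_i(0)=z$ and $Z_i(\pi)=0$. By the variation formulas, the paths $\alpha_i^s=\exp_{\alpha_i}(sY_i+\frac12s^2Z_i)$ satisfy
\begin{equation}\label{eq:second}
\begin{gathered}
L(\alpha_i^s)=\pi+\frac{s^2}2\big(Q_i(\psi_i)-\langle z,v_i\rangle\big)+o(s^2),\\
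\text{where}\quad Q_i(\psi)=\int_0^\pi\big(\psi'^2-K(\alpha_i)\psi^2\big)\,dt .
\end{gathered}
\end{equation}
By \eqref{eq:balance}, at least two distinct geodesics carry positive weight.

\smallskip
\emph{Case 1: Three distinct geodesics carry positive weight.} Then $v_1,v_2,v_3$ are distinct. No two of them are opposite, since otherwise \eqref{eq:balance} would force the third to equal one of these two. So each loop has a corner at $x$, which proves (A).

For $\{i,j,l\}=\{1,2,3\}$, the relations \eqref{eq:balance} give
\[
2\lambda_i\lambda_j\langle v_i,v_j\rangle=\lambda_l^2-\lambda_i^2-\lambda_j^2=2\lambda_i\lambda_j\langle w_i,w_j\rangle .
\]
Hence there is a linear isometry $G\colon T_x\Sigma\to T_y\Sigma$ with $Gv_i=w_i$ for all $i$. It satisfies $G\nu_i(0)=\pm\nu_i(\pi)$. For $u\in T_x\Sigma$ put $b_i=\langle u,v_i\rangle$ and
\[
\psi_i^u(t)=
\begin{cases}
\langle u,\nu_i(0)\rangle\cos t+\langle u,v_i\rangle\sin t&\text{if }G\nu_i(0)=-\nu_i(\pi),\\
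\langle u,\nu_i(0)\rangle&\text{if }G\nu_i(0)=\nu_i(\pi).
\end{cases}
\]
The resulting fields satisfy $Y_i(0)=u$ and $Y_i(\pi)=Gu$, so the paths $\alpha_i^s$ form a $\theta$-graph.

Let $u$ run through an orthonormal basis. Then $\sum_u(\psi_i^u)^2=1$ and $\sum_u((\psi_i^u)')^2\leq1$. Therefore
\[
\sum_u\sum_i\lambda_iQ_i(\psi_i^u)\leq\pi-\sum_i\lambda_i\int_{\alpha_i}K\,ds<0 .
\]
Fix $u$ with $m:=\sum_i\lambda_iQ_i(\psi_i^u)<0$. The map $z\mapsto(\langle z,v_i\rangle)_{i=1,2,3}$ has rank two, so its image is the plane orthogonal to $(\lambda_1,\lambda_2,\lambda_3)$. We can thus choose $z$ with $Q_i(\psi_i^u)-\langle z,v_i\rangle=m$ for all $i$. Now \eqref{eq:second} proves (B).

\smallskip
\emph{Case 2: Exactly two distinct geodesics carry positive weight.} As (A) and (B) do not depend on the numbering, let these be $\alpha_1$ and $\alpha_2$. By \eqref{eq:balance} we have $v_2=-v_1$ and $w_2=-w_1$, and each of the two geodesics has total weight $1/2$. So $\gamma=\alpha_1\bar\alpha_2$ is a closed geodesic of length $2\pi$ with $\Phi(\gamma)\leq0$. If one of the other two loops is a closed geodesic of length $2\pi$, then it shares an edge with $\gamma$, and so it equals $\gamma$ up to orientation. This proves (A).

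Let $\nu$ be a unit normal along $\gamma$. Since $\int_\gamma K\,ds>0$, every smooth function $\psi$ on the parameter circle which is $C^1$-close to $1$ satisfies $Q_1(\psi)+Q_2(\psi)<0$. Vary $\alpha_1$ and $\alpha_2$ with the field $\psi\nu$, and choose $z$ with $2\langle z,v_1\rangle=Q_1(\psi)-Q_2(\psi)$. By \eqref{eq:second}, the paths $\alpha_1^s$ and $\alpha_2^s$, which have the same end points, are shorter than $\pi$ for all small $s\neq0$. For the third edge there are three possibilities.
\begin{itemize}
\item If $\alpha_3$ equals $\alpha_1$ or $\alpha_2$, vary it in the same way.
\item If $\alpha_3$ is not a geodesic of length $\pi$, it is a uniform limit of paths from $x$ to $y$ of length less than $\pi$. Take such a path and join it to the new end points, with $s$ sufficiently small.
\item Otherwise $\alpha_3$ is a geodesic of length $\pi$ with $v_3\neq\pm v_1$. Extend the motion of the end points to a smooth variation of $\alpha_3$. Its first variation is $\langle\psi\nu,w_3\rangle-\langle\psi\nu,v_3\rangle$. As $\langle\nu,v_3\rangle\neq0$, we can choose $\psi$ so that this is nonzero. Then $\alpha_3$ is shortened for one sign of $s$.
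\end{itemize}
This proves (B).

\smallskip
\emph{Step 3: Conclusion.} By (A), Lemma~\ref{lem:extend}(a) applies to the three loops of $(\alpha_1,\alpha_2,\alpha_3)$. Let $\epsilon\leq\rho$ be smaller than the three constants which it provides. For large $k$ the graph $p\circ\Theta_k$ is $\epsilon$-close to $(\alpha_1,\alpha_2,\alpha_3)$. By (B), so is some $\theta$-graph with edges of $g$-length less than $\pi$. Join these two graphs through $\epsilon$-close $\theta$-graphs, and lift this homotopy starting at $\Theta_k$. By Lemma~\ref{lem:extend}(a) it ends in a faulty $\theta$-graph. This contradicts \eqref{eq:nofault}.
\end{proof}

Integrating Proposition~\ref{prop:key} along the Ricci flow gives a sharp bound for $\mu$.

\begin{theorem}\label{thm:mu}
Every metric $g$ on $\Sigma$ satisfies $\area(\Sigma,g)\geq4\mu(g)^2/\pi$.
\end{theorem}

\begin{proof}
Let $g_t$ and $T$ be as in Theorem~\ref{thm:flow}. The function $\omega(t)=\mu(g_t)^2+2\pi^2t$ is continuous on $[0,T)$. Fix $t$ with $r=\mu(g_t)>0$, and let $\kappa>\pi^2/r^2$. Uniformly on $\Sigma$ we have
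\[
g_{t+\tau}=\big(1-\kappa\tau+O(\tau^2)\big)^2\big(1+\tau(\kappa-K_{g_t})\big)^2g_t .
\]
So Lemma~\ref{lem:mu}(a),(c) and Proposition~\ref{prop:key} give $\mu(g_{t+\tau})\geq(1-\kappa\tau-O(\tau^2))\,r$ for small $\tau>0$. Letting $\kappa\to\pi^2/r^2$, we see that the lower right Dini derivative of $\omega$ at $t$ is nonnegative. This holds trivially when $\mu(g_t)=0$. Hence $\omega$ is nondecreasing.

By Theorem~\ref{thm:flow} and Lemma~\ref{lem:mu}(a),(b), we have $\mu(g_t)\to0$ as $t\to T$. Therefore $\mu(g)^2\leq2\pi^2T=\frac\pi4\area(\Sigma,g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Add a small multiple of a round metric to the pull-back by $f$ of the metric of $M$. This gives a metric $g$ on $\Sigma$ of area less than $4a^2/\pi$ for which $f$ is $1$-Lipschitz. Theorem~\ref{thm:mu} gives $\mu(g)<a$, and the claim follows from Lemma~\ref{lem:lift}.
\end{proof}

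We turn to Theorem~\ref{thm:main}. A complete noncompact manifold has infinite diameter, so it suffices to prove the following estimate.

\begin{theorem}\label{thm:diam}
Let $M$ be a complete Riemannian three-manifold with $\scal_M\geq6$ and $\conj M\geq a>\pi/\sqrt3$. Then
\[
\diam M\leq2a+\frac{2\pi a}{\sqrt{9a^2-3\pi^2}} .
\]
\end{theorem}

\begin{proof}
Passing to a double covering if necessary, we may assume that $M$ is oriented. If the estimate fails, there are points $o,o'$ and a number $D>0$ with
\[
d(o,o')>2a+D\qquad\text{and}\qquad6-\frac{8\pi^2}{3D^2}>\frac{2\pi^2}{a^2}.
\]
Smoothing a multiple slightly less than one of $d(o,\cdot)$ (see \cite{GW}) and adding a suitable constant, we obtain a smooth proper function $\eta$, bounded from below, such that $|\nabla\eta|\leq1$, $\eta<0$ on $B_a(o)$, $\eta>D$ on $B_a(o')$, and $0$ and $D$ are regular values. On $V=\{0<\eta<D\}$ put
\[
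h=\frac{4\pi}{3D}\cot\frac{\pi\eta}{D},\qquad\text{so that}\qquad\frac32h^2-2|\nabla h|\geq-\frac{8\pi^2}{3D^2}.
\]

We use the existence theorem for $\mu$-bubbles (\cite{Four}, \cite[Proposition 2.1]{ZhuWidth}, \cite[Section 3]{CL}). Let $\Omega_0=\{\eta\leq\eta_0\}$ for a regular value $\eta_0\in(0,D)$. Since $\overline V$ is compact and $h$ tends to $+\infty$ at $\eta=0$ and to $-\infty$ at $\eta=D$, the functional
\[
\area(\partial\Omega)-\int_V(\mathbf 1_\Omega-\mathbf 1_{\Omega_0})\,h\,\dvol_M
\]
has a minimizer $\Omega$ among the sets which agree with $\Omega_0$ outside a compact subset of $V$, and $\partial\Omega$ is a smooth closed surface in $V$.

Let $S$ be a component of $\partial\Omega$, with outer unit normal $\nu$ and second fundamental form $\mathrm{II}$. Its mean curvature is $\operatorname{tr}\mathrm{II}=h$. The second variation in the direction $\nu$ and the Gauss equation give
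\begin{align*}
0&\geq2\int_S\big(\Ric_M(\nu,\nu)+|\mathrm{II}|^2+\partial_\nu h\big)\\
&=\int_S\big(\scal_M-2K_S+|\mathrm{II}|^2+h^2+2\partial_\nu h\big).
\end{align*}
As $|\mathrm{II}|^2\geq h^2/2$, we obtain $4\pi\chi(S)>\frac{2\pi^2}{a^2}\area S$. So $S$, being orientable, is a two-sphere of area less than $4a^2/\pi$. By Theorem~\ref{thm:area} it is null-homotopic in its open $a$-neighborhood, which contains neither $o$ nor $o'$.

Hence every component of $\partial\Omega$ has intersection number zero with a path from $o$ to $o'$. This is impossible, because $o\in\Omega$ and $o'\notin\Omega$.
\end{proof}

\section{Applications}\label{sec:app}

We begin with the sphere theorem.

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
The universal covering of $M$ satisfies the same bounds as $M$, so it is compact by Theorem~\ref{thm:main}. Thus $M$ is closed and has finite fundamental group. By Perelman's elliptization theorem (see \cite{Per}, \cite{MT}) it is diffeomorphic to a spherical space form.
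\end{proof}

For the other two corollaries, let $\sys_2M$ be the infimum of the areas of the smooth maps $S^2\to M$ which are not null-homotopic. By Theorem~\ref{thm:area}, every complete manifold with $\conj M\geq a$ satisfies
\begin{equation}\label{eq:sys}
\sys_2M\geq4a^2/\pi .
\end{equation}
We compare this with the following upper bound.

\begin{theorem}[Bray, Brendle and Neves \cite{BBN}; J.~Zhu \cite{ZhuSphere}, \cite{ZhuOpen}]\label{thm:upper}
Let $M$ be a complete Riemannian $n$-manifold with positive scalar curvature. Assume that $n=3$ and $\pi_2(M)\neq0$, or that $3\leq n\leq7$ and $M$ is closed, oriented and admits a map of nonzero degree to $S^2\times T^{n-2}$. Then
\[
\inf\scal_M\cdot\sys_2M\leq8\pi .
\]
If equality holds, then the universal covering of $M$ is the Riemannian product of a round two-sphere and $\R^{n-2}$.
\end{theorem}

\begin{cor}\label{cor:both}
Let $M$ be as in Theorem~\ref{thm:upper}, and assume that $\scal_M\geq2/R^2$ for some $R>0$. Then $\conj M\leq\pi R$. Equality holds exactly when the universal covering of $M$ is isometric to $S^2(R)\times\R^{n-2}$.
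\end{cor}

\begin{proof}
If $\conj M\geq\pi R$, then $\sys_2M\geq4\pi R^2$ by \eqref{eq:sys}. So equality holds in Theorem~\ref{thm:upper}, and $\inf\scal_M=2/R^2$. The universal covering is therefore $S^2(R)\times\R^{n-2}$, whose conjugate radius is $\pi R$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:rigid} and~\ref{cor:torus}]
Corollary~\ref{cor:torus} is the case $R=1$ of Corollary~\ref{cor:both}. The case $R=1/\sqrt3$ gives Corollary~\ref{cor:rigid} when $\pi_2(M)\neq0$. If $\pi_2(M)=0$, then the universal covering of $M$ is compact or contractible. Closed aspherical three-manifolds carry no metric of positive scalar curvature \cite{GL}. So $\pi_1(M)$ is finite, and $M$ is diffeomorphic to a spherical space form.
\end{proof}

In dimension four the $\mu$-bubbles are three-dimensional, and one would like to sweep them out by two-spheres of small area. This leads us to a one-parameter version of Theorem~\ref{thm:area}:

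\begin{conjec}
Let $M$ be complete with $\conj M\geq a$, and let $f\colon S^3\to M$ be smooth. If the restriction of $f$ to every level sphere of a height function on $S^3$ has area less than $4a^2/\pi$, then $f$ is null-homotopic.
\end{conjec}

To prove this by our method one would have to treat four geodesics with common end points. For three geodesics the relations \eqref{eq:balance} determine all angles, and this provided the isometry $G$. For four geodesics they do not, and we do not know a substitute for the fields $Y_i$.

\end{document}
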